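\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Zset{\mathbb{Z}}
\def\Qset{\mathbb{Q}}
\def\Rset{\mathbb{R}}
\def\va{\varepsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\SI{\mathcal{SI}}
\def\D{\mathcal{D}}
\def\P{\mathcal{P}}
\def\T{\mathcal{T}}
\def\B{\mathcal{B}}
\def\Sp{\mathrm{Sp}}
\def\Stab{\mathrm{Stab}}

\begin{document}

\title{Finiteness properties of hyperelliptic Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for every $m$, the hyperelliptic Torelli group of genus $g$ is of type $F_m$ as soon as $g$ is large enough. In particular, the kernel of the representation of the braid group onto a hyperelliptic Rauzy--Veech group of large complexity is finitely presented.
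\end{abstract}
\maketitle

\section{Introduction}

The braid group $B_{d+1}$ acts on the first homology of the affine curve $y^2=(x-b_1)\cdots(x-b_{d+1})$. This action is the reduced Burau representation at $t=-1$. It is also the monodromy of the Kontsevich--Zorich cocycle over a hyperelliptic component of a stratum of translation surfaces. Its image is the hyperelliptic Rauzy--Veech group $\mathfrak G_d$, which is an explicit congruence subgroup by the work of A'Campo \cite{AC} and of Avila, Matheus and Yoccoz \cite{AMY}.

The kernel is harder to describe. For $d=2g$, it is the product of $\Zset$ with the \emph{hyperelliptic Torelli group} $\SI_g$. This is the group of mapping classes of a closed surface of genus $g$ which commute with a hyperelliptic involution and act trivially on homology, or equivalently the fundamental group of a component of the branch locus of the period map \cite{Hain}. Mess \cite{Mess} showed that $\SI_2$ is free of infinite rank. Brendle, Margalit and Putman \cite{BMP} proved that $\SI_g$ is generated by the Dehn twists about symmetric separating curves. Brendle, Childers and Margalit \cite{BCM} showed that $H_{g-1}(\SI_g;\Zset)$ is infinitely generated, so that $\SI_3$ is not finitely presented (see also \cite{Sp}). They left open the question of finite presentability in higher genus.

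In this paper, we answer this question in large genus, together with its analogues in all dimensions. Recall that a group is \emph{of type $F_m$} if it has a classifying space with finite $m$-skeleton.

\begin{theorem}\label{t.intro}
For every $m$, there is an integer $g(m)$ such that $\SI_g$ is of type $F_m$ for all $g\geq g(m)$.
\end{theorem}

Thus $\SI_g$ is finitely presented for $g\geq g(2)$, and $H_k(\SI_g;\Zset)$ is finitely generated for $g\geq g(k)$. The proof also covers odd values of $d$.

\begin{corollary}\label{c.intro}
For every $m$, the kernel of $B_{d+1}\to\mathfrak G_d$ is of type $F_m$ for all sufficiently large $d$.
\end{corollary}

The proof is an induction on $m$, whose general step is Theorem \ref{t.main} below. Say that a subgroup is \emph{small} in a group if the $m$-skeleton of its classifying space can be deformed into a finite subcomplex of the ambient classifying space. The argument has three parts.

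First, we study the kernel of the Birman exact sequence for $\SI_g$. This kernel is free of infinite rank, but we show that it contributes only finitely many cells. To push cells towards a compact set, we use commuting multitwists which lie \emph{outside} the Torelli group. They act on homology by unipotent matrices. Since such matrices are distorted in the symplectic group, the cost of returning to the Torelli group is sublinear, while the gain is linear.

Second, we deduce that the stabilizer of a symmetric separating curve of genus one is small in $\SI_g$.

Third, we prove that the complex of such curves whose homology lies in a given sublattice is highly connected. The estimate does not depend on the corank of the sublattice. We can therefore apply it to both halves of an orthogonal splitting of the homology, and play the two resulting actions against each other.

\begin{remark}
By \cite{BCM}, one must have $g(m)\geq m+2$. Our argument gives $g(m)\leq 2^{Cm^2}$ for some constant $C$. We do not know whether $\SI_g$ is of type $F_{g-2}$ for every $g$.
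\end{remark}

The paper is organized as follows. Section \ref{s.def} fixes the notation and states the induction step with its two main ingredients. These are proved in Sections \ref{s.discs} and \ref{s.push}. The induction step is carried out in Section \ref{s.proof}.

\begin{remark}
For the full Torelli group, finite generation of homology in a stable range was proved by Minahan \cite{Mi} in degree two over $\Qset$, and recently by Gaifullin \cite{Ga} in all degrees. Gaifullin's proof uses disjoint homologous curves. These are not available here, because $\SI_g$ contains no bounding pair map. Our Section \ref{s.push} belongs to the theory of Bieri, Neumann, Strebel and Renz \cite{BNS,BR}, in the form given for finite complexes in \cite{FGS}. The use of an arithmetic symmetry group in this theory comes from Ershov--He \cite{EH} and Church--Ershov--Putman \cite{CEP}. Complexes of subsurfaces with homological constraints were studied by Putman \cite{Pu}, with bounds which depend on the number of constraints.
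\end{remark}

\section{The hyperelliptic Torelli group}\label{s.def}

\subsection{Discs and their homology}

Let $S$ be a sphere with a set $W$ of $2g+2$ marked points. Let $H$ be the first integral homology of the double cover of $S$ branched over $W$, and let $G$ be the pure mapping class group of $(S,W)$. Lifting to the cover gives a homomorphism $\rho:G\to\Sp(H)/\pm1$. By the Birman--Hilden theorem, the group $K:=\ker\rho$ is isomorphic to $\SI_g$ (see \cite{BM}).

A \emph{$k$-disc} is a closed disc $D\subset S$ with $k$ marked points in its interior and none on its boundary. We write $|D|=k$, and we call $D$ \emph{odd} if $k$ is odd. Let $H_D\subset H$ be the image of the homology of the preimage of $D$. Let $G_D$ be the pure braid group of $D$, which maps to $G$, and let $T_D$ be the Dehn twist about $\partial D$.

The space $H/2H$ consists of the even subsets of $W$ modulo complementation, and the pairing is the parity of the intersection. The reduction of $H_D$ consists of the even subsets of $D\cap W$. If $D$ is odd, then $H_D$ is unimodular, and its orthogonal is the lattice of the complementary disc.

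For a unimodular symplectic lattice $V$, let $\Sp(V)[2]$ be the congruence subgroup of level two. We use the following result of \cite{AC} (see also \cite{AMY}): \emph{if $D$ is odd, the image of $G_D$ in $\Sp(H_D)$ is $\Sp(H_D)[2]$.}

\begin{lemma}\label{l.coord}
Let $C$ be an odd disc with $|C|\geq3$ and let $D$ be a $3$-disc.
\begin{enumerate}
\item If $H_D\perp H_C$, then $C$ and $D$ have no marked point in common.
\item If $H_D\subset H_C$ and $D\cap W\subset C$, there is a $3$-disc in $C$ with the same marked points and the same lattice as $D$.
\item For each $x\in H$, there is an odd disc $C'\subset C$ with $H_{C'}\perp x$ and $|C'|\geq |C|/2-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, some pair of marked points of $C$ meets some pair of marked points of $D$ in exactly one point.

(2) Take a $3$-disc $D_0\subset C$ with the same marked points as $D$, and $q\in\Sp(H_C)$ with $qH_{D_0}=H_D$. The reduction of $q$ preserves the splitting of $H_C/2H_C$ defined by $H_{D_0}$. Reduction modulo $2$ is onto for the symplectic groups of both summands, so we can arrange that $q\in\Sp(H_C)[2]$. Lift $q$ to $G_C$ and apply it to $D_0$.

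(3) The projection of $x$ to $H_C$ is a multiple of a primitive vector $x'$. The group $\Sp(H_C)[2]$ is transitive on the primitive vectors with a given reduction. Hence $x'$ is the class of a lift of a simple closed curve in $C$. Take $C'$ on the side of this curve which has more marked points of $C$.
\end{proof}

\begin{lemma}\label{l.stab}
Let $\sigma$ be a system of $k\leq g-2$ disjoint $3$-discs $D_1,\dots,D_k$. Then $\Stab_K(\sigma)$ is an extension of $\SI_{g-k}$ by $\Zset^k$. The $K$-orbit of $\sigma$ is determined by the lattices $H_{D_i}$.
\end{lemma}

\begin{proof}
Collapse each $D_i$ to a marked point. The double cover of the new sphere has homology $H':=(\bigoplus H_{D_i})^\perp$, and $\Stab_G(\sigma)$ maps onto its pure mapping class group with kernel $\prod G_{D_i}$. It follows that $\rho(\Stab_G(\sigma))$ is the image of $\prod\Sp(H_{D_i})[2]\times\Sp(H')[2]$. This is the full stabilizer of the lattices $H_{D_i}$ in $\rho(G)$. The first assertion follows, since the kernel of $G_{D_i}\to\Sp(H_{D_i})$ is generated by $T_{D_i}^2$. Two systems with the same lattices have the same marked points, so they are in the same $G$-orbit. The description of $\rho(\Stab_G(\sigma))$ then gives the second assertion.
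\end{proof}

\subsection{Forgetting a pair of marked points}\label{ss.forget}

Let $B$ be a $3$-disc and let $A$ be the complementary disc. We put
$$L:=\Stab_K(B)=\ker\big(G_A\to\Sp(H_A)\big).$$
The group $G_A$ acts on the free group $F:=\pi_1(A\setminus W)$, based on $\partial A$. Let $\pi\subset F$ be the subgroup of words of even length in the standard generators. Lifting loops to the double cover gives an epimorphism $\varphi:\pi\to H_A$. We denote its kernel by $\Pi$.

Let $b\subset B$ be a $2$-disc, and write $H_b=\Zset\beta$. Forgetting the marked points of $b$ defines a homomorphism on $\Stab_G(b)$, which sends $\Stab_K(b)$ to $\SI_{g-1}$. Its kernel $U_b$ is generated by $T_b$ and the maps which push $b$ along the loops in $F$. The push along $u\in\pi$ has a lift which acts on $\beta^\perp$ by
\begin{equation}\label{e.push}
x\mapsto x\pm2\langle x,\varphi(u)\rangle\beta ,
\end{equation}
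and $K\cap U_b$ is isomorphic to $\Pi$, with the natural action of $L$: see \cite[Theorem 1.2 and its proof]{BM}. Thus $\Pi\rtimes L$ is the pull-back of $\Stab_K(b)\to\SI_{g-1}$ along $L\to\SI_{g-1}$.

\subsection{Small maps}

Fix $m\geq1$. We write $B\Gamma$ for a classifying complex of a group $\Gamma$ and $E\Gamma$ for its universal cover. We freely use mapping cylinders to regard maps as inclusions.

\begin{definition}
A map of CW complexes is \emph{$m$-small} if its restriction to the $m$-skeleton is homotopic to a map into a finite subcomplex. A subgroup $\Gamma_0\subset\Gamma$ is \emph{$m$-small} if $B\Gamma_0\to B\Gamma$ is $m$-small.
\end{definition}

This notion is invariant under homotopy equivalences. The homotopy can be chosen stationary on any given finite subcomplex. A map stays $m$-small when one attaches to its source finitely many cells of dimension $\leq m$ and any number of higher cells.

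A group is of type $F_m$ if and only if it is $m$-small in itself. Indeed, in the latter case its classifying space is dominated by a complex with finite $m$-skeleton. We refer to \cite[Chapters 6 and 7]{Ge} for this, for the cell structure of Borel constructions, and for the behaviour of $F_m$ under extensions. Braid groups and arithmetic groups are of type $F_\infty$.

\begin{lemma}\label{l.glue}
Let $\Gamma$ act cocompactly on a simplicial complex $Z$. Suppose that the stabilizer of each simplex fixes it pointwise and is of type $F_{m-1}$, and that the vertex stabilizers are $m$-small in $\Gamma$. If there is an equivariant map $(E\Gamma)^{(m)}\to Z$, then $\Gamma$ is of type $F_m$.
\end{lemma}

\begin{proof}
The inclusion of $(B\Gamma)^{(m)}$ in $B\Gamma$ factors through $E\Gamma\times_\Gamma Z$. Up to homotopy, this space is obtained from the classifying spaces of finitely many vertex stabilizers by attaching cells, and only finitely many of these have dimension $\leq m$.
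\end{proof}

\subsection{Statement of the main result}

Every group is of type $F_0$. So Theorem \ref{t.intro} follows by induction from the next statement.

\begin{theorem}\label{t.main}
Let $m\geq1$ and let $g$ be large enough in terms of $m$. If $\SI_{g-k}$ is of type $F_{m-1}$ for $1\leq k\leq m+1$, then $\SI_g$ is of type $F_m$.
\end{theorem}

Its proof rests on two results. For the first one, fix a marked point $\infty$. In the next two paragraphs and in Section \ref{s.discs}, all discs avoid $\infty$.

An \emph{obstacle} $N$ is a disjoint union of discs, possibly empty, each of which contains a marked point. We write $|N|$ for its number of marked points. For a subgroup $V\subset H$, let $\D(V,N)$ be the following simplicial complex. Its vertices are the isotopy classes of $3$-discs $D\subset S\setminus N$ with $H_D\subset V$, and its simplices are the systems of disjoint discs. We put $\D(V):=\D(V,\emptyset)$.

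We say that $V$ is \emph{$n$-large} if it contains $H_C$ for an odd disc $C$ with $|C|\geq n$.

\begin{theorem}\label{t.conn}
For all $j\geq-1$ and $t\geq 0$, there is an integer $n$, independent of $g$, such that $\D(V,N)$ is $j$-connected whenever $V$ is $n$-large and $|N|\leq t$.
\end{theorem}

\begin{theorem}\label{t.push}
Let $m\geq1$, let $g$ be large enough in terms of $m$, and suppose that $L$ is of type $F_{m-1}$. Then the pull-back of the fibration $B(\Pi\rtimes L)\to BL$ to any finite complex is $m$-small in $B(\Pi\rtimes L)$.
\end{theorem}

\section{Complexes of discs with prescribed homology}\label{s.discs}

\subsection{General remarks on connectivity}

A map is \emph{$\pi_j$-trivial} if it sends every $j$-sphere to a null-homotopic one.

\begin{lemma}\label{l.bad}
Let $j\geq0$ and let $X'$ be a full subcomplex of a simplicial complex $X$. Suppose that $\mathrm{Lk}(\sigma)\cap X'$ is $(j-1)$-connected for each simplex $\sigma$ of dimension $\leq j+1$ with no vertex in $X'$. Then $\pi_j(X')\to\pi_j(X)$ is onto. It is bijective if, moreover, $\mathrm{Lk}(v)\cap X'\to X'$ is $\pi_j$-trivial for each vertex $v\notin X'$.
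\end{lemma}

\begin{proof}
Attach the joins $\sigma*(\mathrm{Lk}(\sigma)\cap X')$ in order of increasing $\dim\sigma$. Up to homotopy, a vertex adds cells of dimension $\geq j+1$, and its $(j+1)$-cells are attached along spheres in its link. The other simplices add cells of dimension $\geq j+2$.
\end{proof}

\begin{lemma}\label{l.two}
Let $j\geq 0$. Consider a compatibility relation, stable under taking faces, between the simplices of two complexes $X$ and $P$. Write $X_\tau$ and $P_\sigma$ for the subcomplexes of simplices compatible with $\tau\subset P$ and $\sigma\subset X$. Suppose that $P$ is $j$-connected, and that $X_\tau$ and $P_\sigma$ are $(j-1)$-connected when $\dim\tau,\dim\sigma\leq j+1$. Then a map on $X$ is $\pi_j$-trivial as soon as it is $\pi_j$-trivial on $X_v$ for each vertex $v$ of $P$.
\end{lemma}

\begin{proof}
Let $Z\subset X\times P$ be the union of the products of compatible simplices. Every $j$-sphere in $X$ lifts to $Z$ up to homotopy. The case $j=0$ follows at once. For $j\geq1$, replace each $X_\tau$ with $\dim\tau\leq j+1$ by a complex with one vertex and no other cell of dimension $<j$. The $j$-skeleton of $Z$ then consists of $P^{(j)}$ and of spheres in the $X_v$. Since $P$ is $j$-connected, the cells over its $(j+1)$-simplices kill $\pi_j(P^{(j)})$ modulo these spheres.
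\end{proof}

We use one result on arc complexes, due to Hatcher and Wahl \cite[Proposition 7.2]{HW}. Take a connected surface of finite type, a nonempty finite set of boundary points, and $k$ interior points. Consider the systems of arcs from the given boundary points to distinct points among these $k$, disjoint away from their origins. \emph{The complex of such systems is $(k-2)$-connected.}

\begin{lemma}\label{l.poset}
Consider a disc with a nonempty finite set of core points and $k$ further points. The poset $\P_k$ of isotopy classes of subdiscs which contain the core and at most $k-1$ further points is $(k-2)$-connected.
\end{lemma}

\begin{proof}
We argue by induction on $k$, the case $k=0$ being void. Let $\mathcal A$ be the poset of systems of arcs from a boundary point to the further points, avoiding the core. It is $(k-2)$-connected. Cutting along a system gives an order-reversing map $\mathcal A\to\P_k$.

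Build the mapping cylinder of this map from $\mathcal A$ by adding the discs $M\in\P_k$ in order of increasing number $i$ of further points. When $M$ is added, its link is the join of $\P_i$ with the poset of systems disjoint from $M$. These are $(i-2)$-connected and $(k-i-2)$-connected, so the link is $(k-2)$-connected. Hence the mapping cylinder is $(k-2)$-connected.
\end{proof}

\subsection{Proof of Theorem \ref{t.conn}}

We begin with $j=-1$. Choose an odd disc $N^+\supset N$ with $3\leq|N^+|\leq t+3$. Apply Lemma \ref{l.coord}(3) to each vector of a basis of $H_{N^+}$. If $n$ is large, we get a $3$-disc $D$ with $H_D\subset V\cap H_{N^+}^\perp$. By parts (1) and (2) of the same lemma, we can take $D$ outside $N^+$. So $\D(V,N)$ is nonempty.

Now let $j\geq0$ and assume the theorem for $j-1$. Below, all obstacles have size bounded in terms of $j$ and $t$. By Lemma \ref{l.coord}(3), all lattices are as large as we wish. So all the complexes $\D(\cdot,\cdot)$ which occur are $(j-1)$-connected.

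\begin{lemma}\label{l.grow}
Let $N\neq\emptyset$. A map on $\D(V,N)$ is $\pi_j$-trivial as soon as it is $\pi_j$-trivial on $\D(V,M)$ for each disc $M\supset N$ with $|M|\leq|N|+3j+3$.
\end{lemma}

\begin{proof}
Let $P$ be the order complex of the poset of these discs $M$. Call a chain $\tau$ in $P$ compatible with a simplex $\sigma$ of $\D(V,N)$ if all their boundary curves are disjoint.

We claim that $P_\sigma$ is $j$-connected. Collapse the components of $N$ to core points, and the discs of $\sigma$ to further points. The poset of all discs containing $N$ and compatible with $\sigma$ has a largest element, so it is contractible. It is obtained from $P_\sigma$ by adding, in order of size, discs with at least $j+2$ further points. Their lower links are $j$-connected by Lemma \ref{l.poset}. This proves the claim, and $P$ is $j$-connected for the same reason.

If $M$ is the largest disc of $\tau$, then $\D(V,N)_\tau$ is the join of $\D(V,M)$ with a complex of discs inside $M$. So it is either equal to $\D(V,M)$ or $j$-connected. We conclude by Lemma \ref{l.two}.
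\end{proof}

Lemma \ref{l.grow} enlarges the obstacle in a direction which we do not control. The next lemma enlarges it in a direction of our choice.

\begin{lemma}\label{l.steer}
Let $b\subset B$ be a $2$-disc and a $3$-disc, disjoint from $N$. If $V\perp H_B$, then $\D(V,N\cup B)\to\D(V,N\cup b)$ is bijective on $\pi_j$.
\end{lemma}

\begin{proof}
Collapse $b$ to a point $p$, and let $S'$ be the marked sphere in which $p$ is forgotten. We regard $\D(V,N\cup B)$ as a complex of curves in $S'\setminus N$. Let $\widehat\D$ be its preimage in the complex of curves of $S'\setminus(N\cup\{p\})$. The fibres of $\widehat\D\to\D(V,N\cup B)$ are trees \cite[Section 7]{KLS}. So this map and its section $\D(V,N\cup B)\to\widehat\D$ are homotopy equivalences.

By Lemma \ref{l.coord}(1), $\D(V,N\cup b)$ is a full subcomplex of $\widehat\D$. We call its vertices \emph{good}. It suffices to check the hypotheses of Lemma \ref{l.bad} for this subcomplex. The good part of the link of a simplex is the join of some $\D(V,N')$ with another complex, so it is $(j-1)$-connected.

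Consider a vertex of $\widehat\D$ which bounds a $3$-disc $D$ disjoint from $b$. It is obtained from a vertex of $\D(V,N\cup B)$ by pushing $b$ along a loop. We may take this loop even, by composing it with a loop inside $B$. By \eqref{e.push}, $H_D$ is the graph of a homomorphism from a unimodular plane in $V$ to $2\Zset\beta$. Let $M_0$ be any $5$-disc which contains $b\cup D$ and avoids $N$. Using \eqref{e.push} again, we can cancel this homomorphism by pushing $b$ inside $M_0$. Hence $M_0$ contains a good vertex.

Every disc $M\supset N\cup b\cup D$ contains such an $M_0$. So $\D(V,M)$ lies in the star of a good vertex. By Lemma \ref{l.grow}, the map $\D(V,N\cup b\cup D)\to\D(V,N\cup b)$ is $\pi_j$-trivial, as required.

Each remaining vertex of $\widehat\D$ bounds a $5$-disc $M_0$ as above. The good part of its link is the join of $\D(V,N\cup M_0)$ with a nonempty set, so it is $j$-connected.
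\end{proof}

We can now finish. Add to $N$ two $1$-discs. By Lemma \ref{l.bad}, the complex for this larger obstacle surjects on $\pi_j(\D(V,N))$. Any disc containing the larger obstacle contains a $2$-disc disjoint from $N$. By Lemma \ref{l.grow}, it is therefore enough to show that $\D(V,N\cup b_0)\to\D(V,N)$ is $\pi_j$-trivial for each $2$-disc $b_0$ disjoint from $N$.

Choose a vertex $B_3$ of $\D(V,N\cup b_0)$, and a $5$-disc $M\supset b_0\cup B_3$ disjoint from $N$. Inside $M$ there are $2$-discs $b_1,b_2$ and $3$-discs $B_1,B_2$ with
$$b_0\subset B_1\supset b_1\subset B_2\supset b_2\subset B_3 .$$
Put $V':=V\cap H_M^\perp$. For each disc $C$ in this chain, consider the map $\D(V',N\cup C)\to\D(V,N)$. For $C=B_3$ it is $\pi_j$-trivial, because its image lies in the star of $B_3$. This property passes from $B_{i+1}$ to $b_i$ by Lemma \ref{l.steer}, and from $b_i$ to $B_i$ by restriction. So it holds for $b_0$. Finally, $\D(V',N\cup b_0)\to\D(V,N\cup b_0)$ is onto on $\pi_j$ by Lemma \ref{l.bad}. This proves Theorem \ref{t.conn}. \qed

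\subsection{A complex of paths}

Take a connected planar surface with a nonempty finite set of boundary points, and with marked points labelled $0$ or $1$. A \emph{chain} is an embedded path which starts at one of these boundary points and passes through exactly eight marked points, with labels $0,1,\dots,0,1$, ending at the last one. Let $\T$ be the complex of isotopy classes of systems of chains which are disjoint away from their origins.

\begin{lemma}\label{l.chains}
For each $j$, the complex $\T$ is $j$-connected if each label occurs often enough.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $j=-1$ being clear. Let $\eta$ be an initial part of a chain, ending at its $i$-th marked point, with $0\leq i\leq8$. Let $\T(\eta)$ be the subcomplex of chains disjoint from $\eta$ away from its origin. We show by descending induction on $i$ that $\T(\eta)\to\T$ is $\pi_j$-trivial.

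For $i=8$, the image lies in a star. For $i<8$, let $P$ be the complex of systems of arcs which continue $\eta$ to a point with the next label. Apply Lemma \ref{l.two} to $\T(\eta)$ and $P$, with disjointness as the relation. The complexes $P$ and $P_\sigma$ are $j$-connected by \cite{HW}. The complexes $\T(\eta)_\tau$ are complexes of chains in cut surfaces, so they are $(j-1)$-connected. The case $i=0$ is the lemma.
\end{proof}

\section{Proof of Theorem \ref{t.push}}\label{s.push}

In this section, $L$ is of type $F_{m-1}$, and $X$ is the finite $(m-1)$-skeleton of $BL$. We put $E:=\pi\rtimes L$, and we extend $\varphi$ to $E$ by zero on $L$. Its kernel is $\Pi\rtimes L$.

Remove small discs around the marked points of $A$ and pass to the double cover. We get a compact surface with fundamental group $\pi$. Each space $Z$ over $BG_A$ carries a bundle $Y(Z)\to Z$ with this fibre, and the base point gives a section. The space $Y(BL)$ is a classifying space for $E$. A \emph{fibre map} is a map which sends fibres to fibres and the section to the section.

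A \emph{height function} for a homomorphism from a fundamental group to a real vector space is a continuous equivariant function on the universal cover. Its variation along a path is well defined. For a homotopy, we write $\Delta h$ for the variation of $h$ along the tracks. Height functions for characters $\chi\circ\varphi$, with $\chi\in\mathrm{Hom}(H_A,\Rset)$, are taken constant along the section.

\subsection{Compression}

In this subsection, $Y\to\B$ is any bundle with compact fibre and a section, over a CW complex. Let $Z\subset\B$ be a finite subcomplex of dimension $\leq k$ such that $(\B,Z)$ is $k$-connected. Let $h$ be a real height function on $Y$. Let $r$ be a height function for an epimorphism from $\pi_1(\B)$ onto a lattice in a Euclidean space. We regard $r$ as a function on the corresponding cover $\bar\B\supset\bar Z$.

We will often use \emph{bounded approximation}: a map from a $k$-complex to a finite subcomplex $\B_1\supset Z$ can be deformed into $Z$, without moving the points already in $Z$, so that $\Delta r$ is bounded in terms of $\B_1$ only. Indeed, one pushes the map off the cells of dimension $>k$, and then applies a fixed deformation of $\B_1^{(k)}$ into $Z$. By trivializing the bundle over the cells, one lifts this deformation to $Y$ with bounded $\Delta h$.

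A \emph{move} is a homotopy of fibre maps from the inclusion $Y(Z)\to Y$ to a map with values in $Y(Z)$. Moves can be iterated. The following is a quantitative form of an argument of Bieri and Renz \cite{BR}.

\begin{lemma}\label{l.compress}
Let $\va>0$. Suppose that for each unit vector $\psi$ there are $a>0$ and a move with $\langle\psi,\Delta r\rangle<-a$ and $|\Delta h|\leq\va a$. Then the inclusion of $Y(\bar Z)$ can be deformed, through fibre maps over a cocompact subcomplex of $\bar\B$, to a map into the bundle over a finite subcomplex of $\bar Z$. The deformation can be taken stationary over any given finite subcomplex of $\bar Z$. Along a track starting at $r=r_0$, one has
$$|r|\leq|r_0|+C,\qquad|\Delta h|\leq2\va|r_0|+C$$
for some constant $C$.
\end{lemma}

\begin{proof}
Each move works for an open set of vectors $\psi$. Cover the unit sphere by finitely many such sets $O_i$, with moves $f_i$ and constants $a_i$, and choose a subordinate partition of unity $\lambda_i$. Concatenating the iterates of $f_i$ gives a homotopy $f_i^s$, $s\geq0$. Up to time $s$, and for $\psi\in O_i$, it satisfies $\langle\psi,\Delta r\rangle\leq-a_is+O(1)$ and $|\Delta h|\leq\va a_is+O(1)$.

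Let $n$ be large. To a point starting at $r_0$, apply successively the $f_i$, for times $n\lambda_i(r_0/|r_0|)/a_i$, and follow each of them by a bounded approximation. We multiply these times by a cut-off function of $|r_0|$ which vanishes on a given ball and equals $1$ outside a larger one. We obtain a homotopy, with tracks of bounded size, from the inclusion to a self-map $\Phi$ of $Y(\bar Z)$. It satisfies $|\Delta h|\leq\va n+C_1$ everywhere, and $\langle r_0/|r_0|,\Delta r\rangle\leq-n+C_1$ outside a ball. Here $C_1$ does not depend on $n$.

Put $n':=n-C_1-1$, and fix $n$ so that $\va n+C_1\leq2\va n'$. For some $C_2$, we have $|r\circ\Phi|\leq\max(|r|-n',C_2)$. Follow the iterates of this homotopy for time $|r_0|/n'$, and end with a bounded approximation.
\end{proof}

\subsection{Reduction to a single character}

A \emph{model} is a finite complex $X_1$ with $(m-1)$-skeleton $X$, together with a map to $BL$ which extends the inclusion of $X$. Any two models are contained in a third one. Let $Y'(X_1)$ be the union of $Y(X)$ with the section over the $m$-cells of $X_1$. Since the fibre is connected, the pair $(Y(X_1),Y'(X_1))$ is $m$-connected.

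Let $\chi\neq0$ be a character of $H_A$, with height function $h$. We say that $\chi$ is \emph{good} for $X_1$ if the inclusion of $Y'(X_1)$ is homotopic in $Y(X_1)$ to a self-map of $Y'(X_1)$, with $\Delta h<0$.

A homotopy which lowers $Y(X)$ may involve new $m$-cells of $BL$, and these must be lowered in turn. The following notion controls this. The model $X_1$ has \emph{cost at most $c$} if, over each closed $m$-cell, there is a continuous family of loops in the fibres with two properties. The loops are based on the section and have $\chi\circ\varphi<0$. Along those which lie over the boundary of the cell, $h$ never exceeds its initial value by more than $c$. Every model has finite cost.

\begin{lemma}\label{l.cost}
Let $X_1$ have cost at most $c$. Suppose that the inclusion $Y(X)\to Y(BL)$ is homotopic, with $\Delta h\leq-c-1$, to a map which factors through $Y'(X_1)$. Then $\chi$ is good for all sufficiently large models.
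\end{lemma}

\begin{proof}
Let $X_2\supset X_1$ be any model such that the homotopy takes place in $Y(X_2)$. Extend the homotopy to $Y'(X_2)$, so that it ends with a self-map $f$ of $Y'(X_2)$.

Deform each $m$-cell of the section, relative to its boundary, by dragging it $k$ times around its family of loops. The cell is replaced by a cylinder in $Y(X)$, capped by a much lower copy of the cell. This defines a self-map $\tau_k$ of $Y'(X_2)$, equal to the identity on $Y(X)$. It has $\Delta h\leq c$ on $Y'(X_1)$, and $\Delta h$ is bounded above independently of $k$.

So $\tau_k\circ f$ has $\Delta h\leq-1$ on $Y(X)$, and $\Delta h\leq C$ everywhere, with $C\geq 0$ independent of $k$. For $k$ large, it has $\Delta h\leq-C-2$ at all points whose image is not in $Y(X)$. Add $C+1$ to $h$ outside $Y(X)$. The modified function decreases by at least $1$ under $\tau_k\circ f$. Hence a high iterate of $\tau_k\circ f$ has $\Delta h<0$.
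\end{proof}

\begin{proposition}\label{p.one}
If some character is good for some model, then the conclusion of Theorem \ref{t.push} holds.
\end{proposition}

\begin{proof}
Let $\mathcal O$ be the set of characters which are good for some model. It is an open cone. If $\chi\in\mathcal O$, then iteration lowers $Y(X)$ by arbitrarily large amounts into $Y'$ of a fixed model. By Lemma \ref{l.cost}, $\chi$ is good for all sufficiently large models.

An element $\gamma\in G_A$ and its inverse induce cellular self-maps of $BL$, covered by fibre maps. Conjugate the above iterates by these maps. They now lower $Y(X)$ by arbitrarily large amounts for the character $\gamma\cdot\chi$, again into $Y'$ of a fixed model. So $\mathcal O$ is invariant under $\Sp(H_A)[2]$.

Identify characters with vectors by the symplectic form. Given $\chi\neq0$, choose an integral $x\in\mathcal O$ with $\langle x,\chi\rangle\neq0$. Suitable even powers of the transvection along $x$ bring the ray of $\chi$ arbitrarily close to the ray of $x$. Hence $\mathcal O$ contains all nonzero characters.

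By compactness of the sphere, all nonzero characters are good for every sufficiently large model $X_2$. Apply Lemma \ref{l.compress} with a point as fibre, $h=0$, $k=m$, a finite complex homotopy equivalent to $Y(X_2)$ as $\B$, and $r$ associated to $\varphi$. The moves are obtained by deforming $\B^{(m)}$ into $Y'(X_2)$, lowering it far enough, and deforming it back. Thus the $m$-skeleton of the cover of $Y(X_2)$ defined by $\varphi$ can be deformed into a finite subcomplex. This cover is the pull-back of $B(\Pi\rtimes L)$ to $X_2$. Every map from a finite complex to $BL$ factors through such an $X_2$.
\end{proof}

We now choose the character. Let $\epsilon:F\to\{\pm1\}$ be the parity. Label the marked points of $A$ by $0$ and $1$, using each label at least $g-1$ times. Let $\alpha:F\to\Zset$ be the map which sends each standard generator to its label and satisfies $\alpha(vw)=\alpha(v)+\epsilon(v)\alpha(w)$. Its restriction to $\pi$ is a homomorphism which kills the conjugates in $F$ of the squares of the generators. So it has the form $\chi\circ\varphi$ with $\chi\neq0$. We keep this $\chi$ until the end of the section. Note that
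\begin{equation}\label{e.conj}
\alpha(uxu^{-1})=\alpha(x)+2\alpha(u)\qquad\text{for }u\in\pi,\ x\in F\setminus\pi .
\end{equation}

Let $\Gamma\subset G_A$ be the stabilizer of $\chi$, and put $Q:=\Gamma/L$. The character $\chi\circ\varphi$ extends by zero on $\Gamma$ to a character $\tilde\chi$ of $\pi\rtimes\Gamma$. From now on, $\B:=E\Gamma/L$. This is a classifying space for $L$ with a free action of $Q$, and we may assume that it contains $X$. We take a height function $h$ for $\tilde\chi$ on $Y(\B)/Q$, constant along the section.

\subsection{Retraction along unipotent subgroups}

Let $\Lambda\subset H_A\otimes\Qset$ be an isotropic subspace of dimension $\geq3$ with $\chi(\Lambda)\neq0$. Put $\Lambda^0:=\Lambda\cap\ker\chi$, and
$$R_\Lambda:=\{q\in Q:(q-1)H_A\subset\Lambda\}.$$
The map $q\mapsto q-1$ identifies $R_\Lambda$ with a lattice in $\mathrm{Sym}^2\Lambda^0\otimes\Rset$. We give all these spaces the norm induced by a fixed Euclidean norm on $\mathrm{End}(H_A\otimes\Rset)$. We denote by $r$ an equivariant map from $\B$ to $R_\Lambda\otimes\Rset$.

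\begin{proposition}\label{p.retract}
Let $Z\supset X$ be an $R_\Lambda$-cocompact subcomplex of $\B$ of dimension $\leq m-1$, and let $\va>0$. The inclusion of $Y(Z)$ can be deformed into $Y(X)$, relative to $Y(X)$, through fibre maps over an $R_\Lambda$-cocompact subcomplex. Along a track starting at $r=r_0$, one has $|r|\leq|r_0|+C$ and $|\Delta h|\leq\va|r_0|+C$ for some constant $C$.
\end{proposition}

\begin{proof}
Write $R=R_\Lambda$. The group $\pi_1(\B/R)$ is of type $F_{m-1}$. After enlarging $Z$, we may assume that $(\B/R,Z/R)$ is $(m-1)$-connected.

Up to homotopy, $\B/R$ fibres over the torus $(R\otimes\Rset)/R$ with fibre $BL$, and the product cell structure has finite $(m-1)$-skeleton. For $t\in R$, lift the translation of the torus along $t$, and make the result cellular over each cell of the torus. This gives a move with $\Delta r=t+O(1)$, where the error does not depend on $t$. Hence there are finitely many moves and constants $c_0,C_0>0$ with the following property. For each linear form $\psi$, one of these moves has
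$$\psi(\Delta r)\leq-c_0|\psi|,\qquad|\Delta h|\leq C_0 .$$

Let $x$ be the vector dual to $\chi$, and take $y\in\Lambda$ with $\chi(y)\neq0$. Then $\Lambda^0$ is an isotropic subspace of the orthogonal of the symplectic plane $\langle x,y\rangle$. So the normalizer of $R$ in $Q$ induces on $\Lambda^0$ a group which contains a lattice of $SL(\Lambda^0\otimes\Rset)$. Since $\dim\Lambda^0\geq2$, each linear form $\psi\neq0$ on $R\otimes\Rset$ has an unbounded orbit under this normalizer.

An element $q$ of the normalizer acts on $Y(\B)/R$ and preserves $h$. Conjugate by $q$ the move attached to $\psi\circ q$, iterate it $n$ times, and compose with fixed deformations between $Z/R$ and $qZ/R$. We get a move with
$$\psi(\Delta r)\leq-nc_0|\psi\circ q|+O(1),\qquad|\Delta h|\leq nC_0+O(1).$$
Take first $|\psi\circ q|$ large and then $n$ large. The hypothesis of Lemma \ref{l.compress} is satisfied with $\va/2$. That lemma brings $Y(Z)$ over a finite complex of dimension $\leq m-1$. This complex deforms into $X$ relative to $X$, because $(\B,X)$ is $(m-1)$-connected.
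\end{proof}

\subsection{Commuting multitwists}

The group $F\rtimes G_A$ is the pure braid group of $A$ with an additional point $p$, and $F=\pi_1(A\setminus W,p)$. Blow up $p$ to a boundary circle with a base point, and let $\T$ be the complex of chains starting there. The braid group acts on $\T$ by means of a parallelization of $A$. We assume that $g$ is so large that $\T$ is $(m-1)$-connected (Lemma \ref{l.chains}).

A chain determines four disjoint $2$-discs, around its subarcs from the first marked point to the second, from the third to the fourth, and so on. For a simplex $\sigma$ of $\T$, let $\Lambda_\sigma\subset H_A\otimes\Qset$ be spanned by the classes of these discs, for all chains of $\sigma$. This subspace is isotropic of dimension $\geq4$, and $\chi$ is odd on each of these classes. It depends only on the $E$-orbit of $\sigma$, and it increases with $\sigma$.

\begin{lemma}\label{l.theta}
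There are elements $\theta_\sigma\in\pi\rtimes\Gamma$, indexed by the simplices of $\T$, such that:
\begin{enumerate}
\item $\tilde\chi(\theta_\sigma)\leq-1$, and the image of $\theta_\sigma$ in $Q$ lies in $R_{\Lambda_\sigma}$;
\item $\theta_{e\sigma}=e\theta_\sigma e^{-1}$ for $e\in E$;
\item $\theta_\sigma$ and $\theta_\tau$ commute when $\tau\subset\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order the marked points. Among the chains of $\sigma$, take the one which contains the smallest marked point, and stop it at its sixth point. Let $D_\sigma$ be a regular neighbourhood of the union of the resulting paths. It is a disc containing $p$. Its marked points are distributed among an odd number of the above $2$-discs, say $b_1,\dots,b_k$.

Choose disjoint paths from $p$ to the curves $\partial b_i$ and $\partial D_\sigma$. They turn these curves into elements $\delta_1,\dots,\delta_k$ and $\delta_0$ of $\pi$. Modulo $2$, $\alpha(\delta_i)$ is the sum of the enclosed labels, so all the $\alpha(\delta_i)$ are odd. Let $n$ be the absolute value of their product.

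Choose a basis of $F$ made of loops around the marked points which begin with these paths. The twist $T_{b_i}$ conjugates the two loops which enter $b_i$ by $\delta_i^{\pm1}$, and fixes the others. The twist $T_{D_\sigma}$ conjugates the loops which leave $D_\sigma$ by $\delta_0^{\pm1}$, and fixes the others. By \eqref{e.conj}, there is a unique choice of signs such that conjugation by
$$\theta_\sigma:=T_{D_\sigma}^{\pm n/\alpha(\delta_0)}\prod_{i=1}^kT_{b_i}^{\pm n/\alpha(\delta_i)}$$
adds $-2n$ to the value of $\alpha$ on each basis element. It then does so on each odd element of $F$.

Write $\theta_\sigma=u\gamma$ with $u\in F$ and $\gamma\in G_A$. As $|D_\sigma|$ is even, $u\in\pi$. So $\gamma$ adds the constant $-2n-2\alpha(u)$ to $\alpha$ on odd elements. But $\gamma$ fixes the odd element $\partial A$. Hence $\alpha(u)=-n$ and $\gamma\in\Gamma$. Also, $\gamma$ is a multitwist about curves whose lifts have classes in $\Lambda_\sigma$. This proves (1). Property (2) follows from the uniqueness of the signs. If $\tau\subset\sigma$, then $D_\tau\subset D_\sigma$ and all the curves involved are disjoint or equal. This proves (3).
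\end{proof}

\subsection{End of the proof}

By Proposition \ref{p.one}, it remains to check the hypothesis of Lemma \ref{l.cost} for our character $\chi$.

\subsubsection{Descent}
The fibre has the homotopy type of a graph. So $Y(X)$ is homotopy equivalent to a finite simplicial complex $Z$ of dimension $\leq m$. Let $\tilde Z$ be the pull-back to $Z$ of the universal cover of $Y(\B)$. Since $\T$ is $(m-1)$-connected, there is an $E$-equivariant map $\tilde Z\to\T$. After subdividing $Z$, we can make it simplicial for the barycentric subdivision of $\T$.

Each vertex $v$ of $\tilde Z$ now carries a simplex $\sigma(v)$ and an element $\theta_{\sigma(v)}$. Adjacent vertices carry commuting elements. For a simplex $c$ of $Z$, let $R(c)$ be the group $R_{\Lambda_\sigma}$, where $\sigma$ is the largest simplex carried by a lift of $c$. It increases with $c$.

For a vertex $v$ of $Z$, let $Z_v$ be the set where the barycentric coordinate of $v$ is at least $1/(2m+2)$. The interiors of these sets cover $Z$, and their nonempty intersections are contractible. Consider the finite complex
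$$Z^\sharp:=\Big\{(z,(t_v))\in Z\times\prod_v\Rset/\Zset\ :\ t_v=0\text{ if }z\notin Z_v\Big\}.$$
The space $Y(\B)/Q$ is aspherical with fundamental group $\pi\rtimes\Gamma$. By Lemma \ref{l.theta}(2) and (3), the map $Z\to Y(\B)/Q$ extends to $Z^\sharp$ in such a way that the $v$-th circle represents $\theta_{\sigma(v)}$.

Take a partition of unity $\lambda_v$ supported in the $Z_v$. Lift the homotopy $z\mapsto(z,(s\lambda_v(z)))$, $s\geq0$, to a homotopy $u_s:Z\to Y(\B)$. On each simplex $c$, fix a branch of $h$ at time $0$ and continue it along all homotopies. By Lemma \ref{l.theta}(1) and the compactness of $Z^\sharp$, the set $u_s(c)$ lies over a fixed $R(c)$-cocompact subcomplex, and on this set
\begin{equation}\label{e.descent}
h\leq-s+O(1),\qquad|r|\leq\kappa s+O(1).
\end{equation}
Here $\kappa>0$ is a constant. Put $\va:=1/(2(m+3)\kappa)$. Below, the error terms and the cocompact subcomplexes may depend on $\va$, but they do not depend on $s$.

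\subsubsection{Return of the $(m-1)$-skeleton}
We treat the simplices $c$ of dimension $\leq m-1$ in order of increasing dimension. Suppose that $\partial c$ is already mapped into $Y(X)$. By bounded approximation, we bring $c$ over the $(m-1)$-skeleton of $\B$. Then we apply Proposition \ref{p.retract} for $R(c)$ to bring it into $Y(X)$, relative to $\partial c$.

We extend this homotopy to each larger simplex $c'$ by retracting $c'\times[0,1]$ onto $(c'\times\{0\})\cup(\partial c'\times[0,1])$. This creates no new values. An $R(c)$-cocompact subcomplex is contained in an $R(c')$-cocompact one, and on it the two functions $r$ differ by a bounded amount. So the second estimate in \eqref{e.descent} is preserved, and each dimension adds at most $\va\kappa s+O(1)$ to the first one.

\subsubsection{Return of the $m$-simplices}
Let $c$ be an $m$-simplex. Its boundary is mapped into $Y(X)$, and its image lies over an $R(c)$-cocompact subcomplex $Z^+\supset X$. By bounded approximation in the total space, we may assume that this image lies in the union of the bundle over the $(m-1)$-skeleton of $Z^+$ with the section over its $m$-cells.

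Apply Proposition \ref{p.retract} to the $(m-1)$-skeleton of $Z^+$. Extend the homotopy over the $m$-cells, inside the section. Each $m$-cell of $Z^+$ becomes a singular disc in $\B$ with boundary in $X$. Attach this disc to $X$ as a new cell, for each of the finitely many $m$-cells met by the image of $c$. Doing so for all $c$, we get a model $X_1$. The inclusion of $Y(X)$ has been deformed to a map which factors through $Y'(X_1)$, with
$$\Delta h\leq-s+(m+1)\va\kappa s+O(1).$$

By cocompactness, the $m$-cells of $Z^+$ carry families of loops of bounded cost. The homotopy of Proposition \ref{p.retract} transports them to families over the new cells. So $X_1$ has cost at most $2\va\kappa s+O(1)$. Since $(m+3)\va\kappa=1/2$, the hypothesis of Lemma \ref{l.cost} holds for $s$ large. This proves Theorem \ref{t.push}. \qed

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

We work under the hypotheses of Theorem \ref{t.main}. By Lemma \ref{l.stab}, $L$ is of type $F_{m-1}$, so Theorem \ref{t.push} applies. We take $BL$ with a single vertex and with finite $(m-1)$-skeleton $X$.

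\subsection{A lemma on normal subgroups}

Put $M:=\pi_m(BL,X)$. For $m=1$, this is $L$. For $m\geq2$, it is the kernel of $\pi_{m-1}(X)\to\pi_{m-1}(BL)$.

Let $P\subset G_A$ be a finite symmetric set which generates, together with $L$, a subgroup $\Gamma_1$ of finite index in $G_A$. For each $p\in P$, choose a cellular self-map of $BL$ which induces conjugation by $p$. It induces an endomorphism $p_*$ of $M$. We call a subgroup of $M$ \emph{closed} if it is invariant under $\pi_1(X)$ and under all the $p_*$.

\begin{lemma}\label{l.closed}
Some finite subset of $M$ is contained in no proper closed subgroup.
\end{lemma}

\begin{proof}
The groups $\Gamma_1$ and $Q_1:=\Gamma_1/L$ are of type $F_\infty$.

Let $m=1$. Take finitely many elements of $L$ which generate $\Gamma_1$ together with $P$. Add finitely many normal generators of $L\cap\langle P\rangle$ in $\langle P\rangle$. A closed subgroup $N$ containing these elements satisfies $N\langle P\rangle=\Gamma_1$ and $N\supset L\cap\langle P\rangle$. Hence $N=L$.

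Let $m\geq2$, and let $N$ range over the closures of the finite subsets of $M$. Choose a finite monoid presentation of $\Gamma_1$ whose generators are the elements of $P$ and a symmetric generating set of $\pi_1(X)$. We claim that, for $N$ large, these generators make $M/N$ a $\Gamma_1$-module.

If $m=2$, the generators act on the finitely generated free group $\pi_1(X)$, by the $p_*$ and by conjugations. Each relation holds modulo finitely many elements of $M$. So $\Gamma_1$ acts on $\pi_1(X)/N$ for $N$ large. Elements of $M$ are trivial in $\Gamma_1$, so $M/N$ is central in $\pi_1(X)/N$.

If $m\geq3$, then $M=H_{m-1}(\tilde X)$, where $\tilde X$ is the universal cover of $X$. The two sides of a relation induce chain homotopic maps on the chains of $EL$. On $M$, their difference factors through the finitely generated module $C_{m-1}(\tilde X)$. So it vanishes modulo $N$ for $N$ large. This proves the claim.

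Let $o_N\in H^m(L;M/N)$ be the class of the central extension $\pi_1(X)/N$ if $m=2$, and the class of the boundary map $C_m(EL)\to M/N$ if $m\geq3$. It is invariant under $Q_1$. The direct limit of the modules $M/N$ is zero. Hence the direct limits of $H^m(\Gamma_1;M/N)$ and of $H^i(Q_1;H^j(L;M/N))$ are zero, for all $i$ and all $j\leq m-1$. By the Hochschild--Serre spectral sequence, so is the direct limit of $H^m(L;M/N)^{Q_1}$. Thus $o_N=0$ for some $N$.

For this $N$, the module $M/N$ is a direct factor of $\pi_1(X)/N$ if $m=2$, and a quotient of $C_{m-1}(\tilde X)$ if $m\geq3$. In both cases it is finitely generated over $\Zset L$. The lemma follows.
\end{proof}

\subsection{Stabilizers of $3$-discs}

\begin{proposition}\label{p.small}
The subgroup $L=\Stab_K(B)$ is $m$-small in $K$.
\end{proposition}

\begin{proof}
Let $f:BL\to BK$ be a map, and let $\Omega\supset f(X)$ be a finite connected subcomplex of $BK$. Denote by $N(f,\Omega)\subset M$ the set of elements whose image can be deformed into $\Omega$ relative to the boundary. It is a $\pi_1(X)$-invariant subgroup. Say that $f$ and $f'$ are \emph{equivalent} if $N(f,\Omega)=N(f',\Omega)$ for all sufficiently large $\Omega$. Homotopic maps are equivalent. For $w\in G$, let $f_w$ be induced by $x\mapsto wxw^{-1}$.

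We claim that $f_w$ and $f_{wu}$ are equivalent when $u\in U_b$ for a $2$-disc $b\subset B$. The inclusion and the conjugation by $u$ are two homomorphisms $L\to\Stab_K(b)$ with the same projection to $\SI_{g-1}$. By Subsection \ref{ss.forget}, $f_w$ and $f_{wu}$ are therefore the composites of two sections of $B(\Pi\rtimes L)\to BL$ with a single map to $BK$. Consider a disc $(D^m,S^{m-1})\to(BL,X)$. Over this disc, the two sections are homotopic through sections, because the fibre is connected. The boundary sphere sweeps out a cylinder of dimension $m$ in the pull-back of the fibration to $X$. By Theorem \ref{t.push}, the image of this cylinder can be deformed into $\Omega$ relative to its ends, for all large $\Omega$, independently of the disc. This proves the claim.

Let $D\supset B$ be a $4$-disc. Number its marked points so that the first one is outside $B$. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard half-twists, with $\sigma_2$ and $\sigma_3$ supported in $B$. The elements $J_1=\sigma_1^2$, $J_2=\sigma_2J_1\sigma_2$ and $J_3=\sigma_3J_2\sigma_3$ commute, and their product is $T_D$. Hence
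$$T_D^2=(J_1J_2)(J_2J_3)(J_1J_3)=(J_1J_2)\,(J_2J_3)\,(\sigma_3J_1J_2\sigma_3^{-1})\,\sigma_3^2 .$$
Let $b$ and $b'$ be the $2$-discs which support $\sigma_2$ and $\sigma_3$. The four factors on the right lie in $U_b$, $U_{b'}$, $U_{\sigma_3(b)}$ and $U_{b'}$. So $f_{T_D^2}$ and $f_{T_D^{-2}}$ are equivalent to $f_1$.

On the other hand, $T_D^2$ belongs to $G_A$, and it acts on $H_A$ as a nontrivial power of a transvection. As $D$ varies, these matrices generate an infinite normal subgroup of $\Sp(H_A)[2]$. By the normal subgroup theorem of Margulis \cite{Ma}, this subgroup has finite index. It is then generated by finitely many of them. Let $P$ consist of the corresponding $T_D^{\pm2}$.

For $p\in P$, the map $f_p$ is homotopic to the composite of the chosen self-map of $BL$ with $f_1$. Since $f_p$ is equivalent to $f_1$, the subgroup $N(f_1,\Omega)$ is closed for $\Omega$ large. It also contains the finite set of Lemma \ref{l.closed} for $\Omega$ large. So $N(f_1,\Omega)=M$, and all the $m$-cells of $BL$ can be deformed into $\Omega$.
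\end{proof}

\subsection{The induction step}

Choose an odd disc $C$, avoiding $\infty$, with $|C|\in\{g,g+1\}$. Put $V_1:=H_C$ and $V_2:=H_C^\perp$. Both are $(g-1)$-large. For $g$ large, $\D(V_1)$ and $\D(V_2)$ are $(m-1)$-connected by Theorem \ref{t.conn}. Let $G_1\subset G$ be generated by $K$ and $G_C$, so that $G_1/K\simeq\Sp(V_1)[2]$. This group acts on both complexes.

\begin{lemma}\label{l.G1}
The group $G_1$ is of type $F_m$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{l.glue} to the $m$-skeleton of $\D(V_1)$. The group $\Sp(V_1)$ is transitive on tuples of orthogonal unimodular planes of a given length. So Lemma \ref{l.stab} shows that $G_1$ has finitely many orbits of simplices.

The stabilizer of a simplex $\sigma$ in $G_1$ is an extension of an arithmetic group by $\Stab_K(\sigma)$. The latter is of type $F_{m-1}$ by Lemma \ref{l.stab}. Hence $\Stab_{G_1}(\sigma)$ is of type $F_{m-1}$. Moreover, its classifying space is obtained from that of $\Stab_K(\sigma)$ by attaching cells, of which only finitely many have dimension $\leq m$. By Proposition \ref{p.small}, the vertex stabilizers are therefore $m$-small in $G_1$. The equivariant map required by Lemma \ref{l.glue} exists because $\D(V_1)$ is $(m-1)$-connected.
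\end{proof}

By Lemma \ref{l.G1}, we can choose $EG_1$ with cocompact $m$-skeleton. This skeleton admits a $G_1$-equivariant cellular map to $\D(V_2)$. Its image lies in a $G_1$-cocompact subcomplex $Z$ of dimension $\leq m$.

The group $G_1$ preserves every sublattice of $V_2$. By Lemma \ref{l.stab}, its orbits of simplices in $Z$ are thus $K$-orbits, and $K$ acts cocompactly on $Z$. The stabilizers in $K$ are of type $F_{m-1}$, and the vertex stabilizers are $m$-small by Proposition \ref{p.small}. Since $EG_1$ is also a model for $EK$, Lemma \ref{l.glue} shows that $K$ is of type $F_m$. This completes the proofs of Theorems \ref{t.main} and \ref{t.intro}. \qed

\subsection{Proof of Corollary \ref{c.intro}}

By \cite[Section 5]{BCM}, the kernel of $B_{d+1}\to\mathfrak G_d$ is isomorphic to $K\times\Zset$ for $d=2g$, and to $\Stab_K(b)\times\Zset$ for $d=2g-1$, where $b$ is a $2$-disc. The first case is Theorem \ref{t.intro}.

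In the second case, $L$ is of type $F_m$ for $g$ large. Theorem \ref{t.push}, applied to the finite $m$-skeleton of $BL$, shows that $\Pi\rtimes L$ is $m$-small in itself, hence of type $F_m$. The group $\Stab_K(b)$ is the quotient of $\Pi\rtimes L$ by an infinite cyclic normal subgroup, so it is of type $F_m$ as well. \qed

\end{document}
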